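\documentclass[a4paper]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\Ah}{A_{\mathrm{hom}}}
\newcommand{\sC}{\mathsf C}
\newcommand{\W}{\mathcal W}
\newcommand{\ii}{\mathrm i}
\newcommand{\col}{\operatorname{col}}
\newcommand{\eps}{\varepsilon}

\title[Homogenized coefficients in subpolynomial time]{Subpolynomial computation of homogenized coefficients of random media via localized sparse expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
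The homogenized coefficient of a random medium is an average over infinitely many parameters of equal influence. The best known algorithms need about $\eps^{-2}$ operations to reach accuracy $\eps$, and this is optimal if the medium is accessible only through samples. We show that this barrier disappears when the law of the medium is known. For the random checkerboard in $\R^d$ and the random conductance model on $\Z^d$, in every dimension and at every finite contrast, we give a deterministic algorithm that needs $\eps^{-o(1)}$ bit operations. The method represents local responses of the medium in parameter-independent polynomial spaces, restricts them to sparse index sets by holomorphy, and averages them before they are coupled at the next scale.
\end{abstract}

\maketitle

\section{Introduction}

On large scales, diffusion in a stationary random medium is described by a single matrix, the homogenized coefficient $\Ah$ \cite{PV,JKO}. Apart from special cases, such as laminates and self-dual planar models, no formula for $\Ah$ is known, and its computation meets two difficulties. The corrector equation is posed on the whole space and couples distant regions through a kernel that is not absolutely integrable. Moreover, its solution has to be averaged over infinitely many random parameters, none of which is less important than the others.

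Sampling methods solve the corrector equation for realizations of the medium. On a periodic box of side $L$, the result fluctuates at order $L^{-d/2}$ \cite{GNO}, so that accuracy $\eps$ requires a volume of order $\eps^{-2}$. For the random conductance model, Mourrat \cite{Mou} gave a multiscale algorithm whose total cost is essentially of this order. He also proved that the exponent $2$ cannot be improved by algorithms that learn about the medium by querying a realization. His method was extended to the continuum in \cite{HMS}.

This lower bound does not apply if the law is known, as it is for the standard model problems. Antithetic variables, control variates and special quasirandom structures all exploit such knowledge \cite{BLL,LLM,Fis}. Their proven gains concern the constant and not the exponent. The perturbation series for $\Ah$ converges geometrically \cite{GP}, and its first terms have been evaluated \cite{Luck}. However, the term of order $k$ is a sum over $k^{\Theta(k)}$ diagrams, and $k\sim\log(1/\eps)$ is needed. Sparse polynomial methods for parametric equations rely on a decaying influence of the parameters \cite{CD}, and the known low-rank bounds deteriorate with their number \cite{BC,BY}. To our knowledge, it has been open whether knowledge of the law permits any exponent smaller than $2$.

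In this work, we show that it permits every positive exponent. For media that are independent from one unit cube to the next, we compute $\Ah$ deterministically in
\[
 \exp\Bigl(O\bigl((\log\tfrac1\eps)^{1-\frac1{3d+2}}(\log\log\tfrac1\eps)^2\bigr)\Bigr)=\eps^{-o(1)}
\]
bit operations. Our approach is similar in spirit to the localization principle of Alber, Bachmayr, Scheichl and Yang \cite{ABSY}. In place of the global parameter-to-solution map, they approximate local objects that depend on few parameters. They transfer these objects to a parameter-independent space, use holomorphy to approximate them on sparse index sets, and couple the subdomains only afterwards. We also localize, but recursively, and for averages. Our local object is the response of a group of cells to an incoming field. It is a matrix, so the Grassmannian interpolation of \cite{ABSY} is not needed. Averaging eliminates the parameters of these cells and leaves a polynomial in a few coordinates of the incoming field. These coordinates play the role of the local parameters at the next scale.

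The analysis begins with an expansion of the long-range kernel in polynomials on dyadic cubes, as in the fast multipole method \cite{GR}. Holomorphy in one auxiliary variable gives a joint bound of order $k\log k$ on the degrees and relative distances of all kernel factors in a term of the series. Only $\exp(o(k))$ monomials obey this bound on a sufficiently small set of cubes. To work with such monomials, one must avoid recording how a walk pairs its entries into a region with its exits. We achieve this by the supersymmetric representation of walks \cite{PS,McK,BIS}. Determinants serve a similar purpose in \cite{BCKN}.

The remaining task is to keep the set of cubes small. We eliminate the scales in groups, using the connected expansions of renormalization theory \cite{GN}, and cut the problem both between scales and in space. Each term of the series has few interactions across at least one of several shifted families of cuts. This is the shifting technique of Baker \cite{Bak}, and our spatial shifts follow Chan \cite{Chan}. The closest precedent for its use in exact counting that we know of is Zbarsky's subexponential enumeration of self-avoiding walks \cite{Zb}. There the walks take nearest-neighbour steps, whereas here they range over $\exp(\Theta(k\log k))$ cells.

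The paper is structured as follows. Section~\ref{sec:exp} introduces the setting, states the main result, Theorem~\ref{thm:main}, and approximates $\Ah$ by a finite algebraic expression in Theorem~\ref{thm:trunc}. Section~\ref{sec:eval} evaluates this expression exactly by a local recursion, whose cost is bounded in Proposition~\ref{prop:cost}. Section~\ref{sec:tech} contains the proofs of the auxiliary results.

\section{Localized expansion of the homogenized coefficient}\label{sec:exp}

In this section, we reduce the computation of $\Ah$ to an algebraic problem. First, we recall the perturbation series. Second, we restrict its kernel to finitely many scales. Third, we expand each scale in local polynomials and truncate the expansion by holomorphy.

\subsection{Problem setting}
Let $d\ge2$ and $\X\in\{\R^d,\Z^d\}$. For $\X=\R^d$, $\nabla_a$ denotes the partial derivative in direction $a$. For $\X=\Z^d$, it denotes the forward difference, and integrals are sums. In both cases $\nabla_a^*$ is the adjoint. We consider the operator $\nabla^*\cdot A\nabla$ with
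\[
 A(x)=I-b(x),\qquad b(x)=b_v\quad\text{for }x\in v+[0,1)^d,\ v\in\Z^d.
\]

\begin{assumption}\label{ass}
The $b_v$ are independent and identically distributed real symmetric $d\times d$ matrices with $0\le b_v\le\theta I$ for some $\theta\in(0,1)$. Each mixed moment of order $n$ of the entries of $b_0$ can be computed to accuracy $2^{-N}$ in $(n+N)^{O(1)}$ bit operations.
\end{assumption}

Up to scaling, the first condition allows any finite contrast. The second holds, for example, for every finitely supported law with rational data. Scalar $b_v$ on $\R^d$ give the random checkerboard, and diagonal $b_v$ with independent entries on $\Z^d$ give the random conductance model.

Let $\mathcal H$ be the Hilbert space of random vector fields $F$ that are stationary under integer shifts, jointly with $b$. Its norm is $\|F\|=\langle|F|^2\rangle^{1/2}$, where $\langle F\rangle=\E\int_{[0,1)^d}F$. Let $\mathcal H_{\rm pot}$ be the closure of the gradients of stationary functions. The homogenized coefficient is given by
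\[
 \Ah e=\langle A(e+\chi_e)\rangle,\qquad e\in\R^d,
\]
where $\chi_e\in\mathcal H_{\rm pot}$ is determined by $A(e+\chi_e)\perp\mathcal H_{\rm pot}$; see \cite{JKO}. Constants $C$ may change from line to line and depend only on $d$, $\theta$ and the constants in Assumption~\ref{ass}.

\begin{theorem}\label{thm:main}
Let Assumption~\ref{ass} hold and $\delta=1/(3d+2)$. There is a deterministic algorithm which, given $\eps\in(0,1/10)$, computes a matrix $\widehat A$ with $|\widehat A-\Ah|\le\eps$ in at most
\[
 \exp\bigl(C(\log\tfrac1\eps)^{1-\delta}(\log\log\tfrac1\eps)^2\bigr)
\]
bit operations.
\end{theorem}

The proof is given at the end of Section~\ref{sec:eval}. Until then, $k$ denotes a sufficiently large integer, which will be chosen proportional to $\log(1/\eps)$.

\subsection{Scale decomposition}
Let $K$ be the orthogonal projection onto $\mathcal H_{\rm pot}$. The corrector equation reads $\chi_e=Kb(e+\chi_e)$. Since $\langle\chi_e\rangle=0$, we obtain the classical series
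\begin{equation}\label{eq:series}
 \Ah=I-\sum_{n\ge1}\Gamma_n,\qquad \Gamma_n=\langle b(Kb)^{n-1}I\rangle,\qquad|\Gamma_n|\le\theta^n.
\end{equation}
Let $\sigma_a(p)$ be the symbol of $\nabla_a$, that is, $\ii p_a$ or $e^{\ii p_a}-1$, and let $\omega(p)=\sum_a\sigma_a(p)\sigma_a(-p)$. By the spectral theorem for the translation group, $K$ is the Fourier multiplier with symbol $\sigma(p)\sigma(-p)^\top/\omega(p)$ for $p\neq0$ and symbol $0$ at $p=0$.

For $\ell\in\Z$, let $K_\ell$ be the convolution kernel with symbol
\[
 \sigma(p)\sigma(-p)^\top\int_{4^{\ell-1}}^{4^\ell}e^{-t\omega(p)}\,dt.
\]
For $\X=\Z^d$, we instead integrate over $[0,1]$ when $\ell=0$ and set $K_\ell=0$ for $\ell<0$. The operators $K^{(j)}=\sum_{|\ell|\le j}K_\ell$ are contractions on $\mathcal H$ and converge strongly to $K$. Moreover, $\int K_\ell=0$. For integer vectors, $|\cdot|$ denotes the $\ell^1$-norm.

\begin{lemma}\label{lem:kernel}
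For $\alpha,\alpha'\in\N_0^d$ and $n=|\alpha|+|\alpha'|$, we have
\[
 |\nabla^\alpha(\nabla^*)^{\alpha'}K_\ell(x)|\le C^{n+1}\sqrt{n!}\;2^{-\ell(d+n)}\exp(-2^{-\ell}|x|_1).
\]
\end{lemma}

\begin{lemma}\label{lem:cutoff}
Let $\Gamma_n^{(j)}=\langle b(K^{(j)}b)^{n-1}I\rangle$. If $C_0$ is sufficiently large and
\begin{equation}\label{eq:B}
 B=\lceil C_0k\log k\rceil,
\end{equation}
then $\sum_{n\le k}|\Gamma_n-\Gamma_n^{(B)}|\le2^{-k}$.
\end{lemma}

The proofs are given in Section~\ref{sec:kernelproofs}. From now on, $B\ge6k$ is given by \eqref{eq:B}. The lowest level is $\ell_0=-B$ for $\X=\R^d$ and $\ell_0=0$ for $\X=\Z^d$.

\subsection{Local polynomial spaces and holomorphy}
A \emph{cube of level $\ell$} is a set $Q=x_Q+[0,2^\ell)^d$ with $x_Q\in2^\ell\Z^d$. Its parent is denoted by $Q^+$, and $Q^*$ is the union of $Q$ and its $3^d-1$ neighbours. The \emph{offset} of two cubes $Q,Q'$ of level $\ell$ is $\nu=2^{-\ell}(x_Q-x_{Q'})$.

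Let $\pi_\alpha(x)=x^\alpha/\alpha!$ on $\R^d$ and $\pi_\alpha(x)=\prod_a\binom{x_a}{\alpha_a}$ on $\Z^d$. In both cases,
\begin{equation}\label{eq:pi}
 \pi_\alpha(x+x')=\sum_{\gamma\le\alpha}\pi_\gamma(x)\pi_{\alpha-\gamma}(x'),\qquad
 0\le\pi_\alpha\le\frac{2^{\ell|\alpha|}}{\alpha!}\quad\text{on }[0,2^\ell)^d\cap\X.
\end{equation}
We set $\kappa_\ell(\nu,\alpha,\alpha')=\nabla^\alpha(\nabla^*)^{\alpha'}K_\ell(2^\ell\nu)$ and define the kernel
\begin{equation}\label{eq:Kz}
 K(z;x,x')=\sum_{\ell=\ell_0}^B\sum_{\alpha,\alpha'}z^{|\nu|+|\alpha|+|\alpha'|}\,\kappa_\ell(\nu,\alpha,\alpha')\,\pi_\alpha(x-x_Q)\,\pi_{\alpha'}(x'-x_{Q'}),
\end{equation}
where $Q\ni x$ and $Q'\ni x'$ are the cubes of level $\ell$ and $\nu$ is their offset. By Taylor's or Newton's formula, $K(1)=K^{(B)}$. Since $K(z)$ is invariant under shifts in $2^B\Z^d$, we put
\begin{equation}\label{eq:Gz}
 \Gamma_n(z)=2^{-Bd}\int_{[0,2^B)^d}\E\bigl[b(K(z)b)^{n-1}I\bigr](x)\,dx,
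\end{equation}
so that $\Gamma_n(1)=\Gamma_n^{(B)}$.

Next, we round the data. We replace the entries of $\kappa_\ell(\nu,\alpha,\alpha')$ with $|\nu|+|\alpha|+|\alpha'|\le B$, and the moments of $b_0$ of orders $1,\dots,k$, by multiples of $2^{-k^4}$ at distance at most $2^{-k^4}$. All other $\kappa_\ell$ are replaced by zero. The rounded coefficients are denoted by $\widetilde\kappa_\ell$. Let $\widetilde\E$ be the linear functional on polynomials of degree at most $k$ in the entries of the $b_v$ that is multiplicative over distinct $v$ and returns the rounded moments. We define $\widetilde K(z)$ and $\widetilde\Gamma_n(z)$ by \eqref{eq:Kz} and \eqref{eq:Gz} with these data, and set
\begin{equation}\label{eq:Ak}
 \widehat A_k=I-\sum_{n=1}^k\sum_{j=0}^B[z^j]\,\widetilde\Gamma_n(z),
\end{equation}
where $[z^j]$ extracts the coefficient of $z^j$.

\begin{lemma}\label{lem:data}
The rounded data can be computed in $k^{O(1)}$ bit operations.
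\end{lemma}

The proof is given in Section~\ref{sec:dataproof}.

\begin{theorem}\label{thm:trunc}
The map $z\mapsto K(z)$ is holomorphic for $|z|<e$, with values in the bounded operators on $L^\infty(\X)^d$, and its norm is at most $CB$ for $|z|\le2$. If $C_0$ is sufficiently large, then
\[
 |\Ah-\widehat A_k|\le C(\theta^k+2^{-k}).
\]
\end{theorem}

\begin{proof}
The sum of $1/(\alpha!\alpha'!)$ over $|\alpha|+|\alpha'|=n$ equals $(2d)^n/n!$. By Lemma~\ref{lem:kernel} and \eqref{eq:pi}, the absolute values of the terms of one level in \eqref{eq:Kz}, integrated in $x'$, therefore sum to at most
\[
 C\sum_{\nu\in\Z^d}(|z|/e)^{|\nu|}\sum_{n\ge0}\frac{(C|z|)^n}{\sqrt{n!}}.
\]
There are at most $2B+1$ levels, which proves the first assertion.

It follows that $|\Gamma_n(z)|\le(CB)^k$ for $n\le k$ and $|z|\le2$. By Cauchy's estimate, truncating these functions after $z^B$ changes $\sum_{n\le k}\Gamma_n(1)$ by at most $k(CB)^k2^{-B}\le2^{-k}$.

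In the truncated sum, every coefficient $\kappa_\ell$ and every basis polynomial is bounded by $2^{O(B^2)}$. Each of the at most $k$ kernel factors involves $2^{O(B)}$ choices of indices and an integration volume $2^{O(B)}$. Rounding thus causes an error of at most $2^{O(kB^2)-k^4}\le2^{-k}$. We conclude with \eqref{eq:series} and Lemma~\ref{lem:cutoff}.
\end{proof}

\section{Sparse evaluation by local averaging}\label{sec:eval}

We now compute $\widehat A_k$ exactly. We first write it as a coefficient of a polynomial in local field coordinates. We then show that the logarithm of this polynomial obeys a recursion over groups of scales, in which a single local polynomial has to be stored. Finally, we bound the cost of one step of the recursion. Throughout, we use the parameters
\begin{equation}\label{eq:param}
 m=\lceil k^\delta\rceil,\qquad q=\text{the least odd integer}\ge k^{2\delta},\qquad g=\lceil\log_2(2k(B+6))\rceil.
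\end{equation}

\subsection{Contractions}
A \emph{variable} $\xi$ is a quadruple $(\varphi,\bar\varphi,\psi,\bar\psi)$ of indeterminates. The members $\varphi,\bar\varphi$ are even and commute with everything. The members $\psi,\bar\psi$ are odd and anticommute with all odd indeterminates. Linear substitutions act on the four members in the same way.

We consider polynomials in finitely many variables over a commutative $\mathbb Q$-algebra. For a family $(\xi_u)$ and matrices $S,\sC$, let
\[
 (\xi,S\xi)=\sum_{u,v}S_{uv}(\bar\varphi_u\varphi_v+\bar\psi_u\psi_v),\qquad
 \Delta_{\sC}=\sum_{u,v}\sC_{uv}(\partial_{\varphi_u}\partial_{\bar\varphi_v}-\partial_{\psi_u}\partial_{\bar\psi_v}),
\]
with left derivatives. The \emph{contraction} of $F$ with \emph{covariance} $\sC$ is $\W_{\sC}F=(e^{\Delta_{\sC}}F)|_{\xi=0}$. Variables outside the family are left unchanged. The following rules are standard, cf.\ \cite{BIS}, and are proved in Section~\ref{sec:algproofs}.

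\begin{lemma}\label{lem:wick}
\begin{enumerate}
\item[(i)] For a matrix $T$ and uncontracted variables $\zeta$, we have $\W_{\sC}[F(T\xi+\zeta)]=(e^{\Delta_{T\sC T^\top}}F)(\zeta)$.
\item[(ii)] If $\sC_{uv}=\sC_{vu}=0$ whenever $\xi_u$ occurs in $F_1$ and $\xi_v$ occurs in $F_2$, then $\W_{\sC}(F_1F_2)=\W_{\sC}F_1\cdot\W_{\sC}F_2$.
\item[(iii)] If the entries of $S$ are nilpotent, then
$e^{\Delta_{\sC}}\exp(\xi,S\xi)=\exp\bigl(\xi,S(I-\sC S)^{-1}\xi\bigr)$.
\end{enumerate}
\end{lemma}

We use two consequences of (i). A variable may be replaced by several copies that inherit its covariances. Furthermore, contracting $F(\xi)$ with $\sC'+\sC''$ is the same as contracting $F(\xi'+\xi'')$ with $\sC'$ in $\xi'$ and with $\sC''$ in $\xi''$.

\subsection{Hierarchical representation}
We divide the levels into groups of length $g$, which are coloured cyclically by $\col(\ell)=\lfloor(\ell-\ell_0)/g\rfloor\bmod m$. The coefficient ring is
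\[
 \mathcal R=\mathbb Q[s,z,y_0,\dots,y_{m-1}]/(s^{2k+1},z^{B+1}).
\]
Here $s$ counts the order in the series, and $y_c$ counts interactions of colour $c$. We work on the torus of side $2^{N+3}$ for some $N>B+g$.

For each cube $Q$ of level $\ell_0\le\ell\le N$, each $|\alpha|\le B$ and each component $a\in\{1,\dots,d\}\cup\{1,\dots,d\}^2$, we introduce variables $\xi_{Q,\alpha,a}$ and $\zeta_{Q,\alpha,a}$. They have level $\ell$, colour $\col(\ell)$ and \emph{degree} $|\alpha|$. The variable $\xi$ describes the field created at level $\ell$, and $\zeta$ describes the sum of the fields from level $\ell$ upwards. This is expressed by the substitution
\begin{equation}\label{eq:subst}
 \zeta_{Q,\alpha,a}\ \longmapsto\ y_{\col(\ell)}\,\xi_{Q,\alpha,a}+\sum_{\gamma\ge\alpha,\ |\gamma|\le B}z^{|\gamma|-|\alpha|}\,\pi_{\gamma-\alpha}(x_Q-x_{Q^+})\,\zeta_{Q^+,\gamma,a}.
\end{equation}

The covariance of the $\xi$ is defined as follows. For cubes $Q,Q'$ of the same level $\ell\le B$ with offset $|\nu|\le B$, and for $a,a'\in\{1,\dots,d\}$,
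\begin{equation}\label{eq:cov}
 \sC(\xi_{Q,\alpha,a},\xi_{Q',\alpha',a'})=z^{|\nu|}\,\widetilde\kappa_\ell(\nu,\alpha,\alpha')_{aa'}.
\end{equation}
For each unit cube $V$, the variable $\xi_{V,0,(a,a')}$ has covariance $1$ with itself. All other covariances vanish. We write $\W_{<L}$ for the contraction of all $\xi$ of level less than $L$.

On a cube $Q$ of level $\ell_0$, define the field
\[
 \Phi_a(x)=\sum_{|\alpha|\le B}z^{|\alpha|}\pi_\alpha(x-x_Q)\,\zeta_{Q,\alpha,a},\qquad a=1,\dots,d.
\]
Let $\beta_Q$ and $\bar\beta_Q$ be the $d\times d$ matrices formed by the two even members of the variables $\zeta_{Q,0,(a,a')}$. With $\mu(X)=\sum_{n\le k}\widetilde\E(b_0:X)^n/n!$, we set
\begin{equation}\label{eq:init}
 u_Q=s\int_Q(\Phi(x),\beta_Q\Phi(x))\,dx+2^{\ell_0d}\log\mu(s\bar\beta_Q).
\end{equation}
Let $Z^{[L]}$ be the result of applying \eqref{eq:subst} to $\exp(\sum_Qu_Q)$ successively at all levels below $L$.

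We say that we \emph{insert a constant field} at level $N$ if we replace $\zeta_{Q,0,a}$ by $(\varphi_a,\bar\varphi_a,0,0)$ for $a\in\{1,\dots,d\}$ and all $Q$ of level $N$, and replace all other variables by zero.

\begin{proposition}\label{prop:rep}
Insert a constant field into $\log\W_{<N}Z^{[N]}$. Let $\Gamma_{aa'}\in\mathcal R$ be the coefficient of $\bar\varphi_a\varphi_{a'}$, divided by the volume of the torus. Then
\[
 \Gamma=\sum_{n=1}^k(y_{\col(0)}s)^{2n}\,\widetilde\Gamma_n(z,y),
\]
where $\widetilde\Gamma_n(z,y)$ is $\widetilde\Gamma_n(z)$ with level $\ell$ of the kernel multiplied by $y_{\col(\ell)}^2$. In particular, $\Gamma$ does not depend on $N$, has total degree at most $4k$ in $y$, and the sum of its coefficients is $I-\widehat A_k$.
\end{proposition}

\begin{proof}
We first contract the matrix components. Among these, only the variables $\xi_{V,0,(a,a')}$ have nonzero covariance. Hence $\beta_Q$ and $\bar\beta_Q$ may be replaced by $y_{\col(0)}$ times the corresponding even members of these variables, for the unit cube $V\supset Q$. The second terms in \eqref{eq:init} then add up to one term $\log\mu$ for each $V$.

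The contraction of $\varphi^n\bar\varphi^{n'}$ with covariance $1$ is $n!$ if $n=n'$ and zero otherwise. Contraction against $\mu$ therefore replaces each monomial in the entries of $\beta$ by its rounded moment. With $\lambda=(y_{\col(0)}s)^2$, the result is
\[
 \widetilde\E\exp\Bigl(\lambda\int(\Phi(x),b(x)\Phi(x))\,dx\Bigr).
\]

Let $Q_\ell$ be the cube of level $\ell$ containing $x$. By \eqref{eq:pi}, the substitutions turn $\Phi$ into
\[
 \Phi_a(x)=\sum_{\ell<N}y_{\col(\ell)}\sum_\alpha z^{|\alpha|}\pi_\alpha(x-x_{Q_\ell})\,\xi_{Q_\ell,\alpha,a}+\sum_\alpha z^{|\alpha|}\pi_\alpha(x-x_{Q_N})\,\zeta_{Q_N,\alpha,a}.
\]
By \eqref{eq:cov}, the first sum has the covariance kernel $\widetilde K(z,y)$, that is, $\widetilde K(z)$ with the stated factors $y^2_{\col(\ell)}$. The second sum becomes a constant field $\Phi^0$. We apply Lemma~\ref{lem:wick}(i) and (iii) to the finitely many variables $\zeta$ of level $\ell_0$ and obtain
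\[
 \W_{<N}Z^{[N]}=\widetilde\E\exp\Bigl(\sum_{n=1}^k\lambda^n\int\bigl(\Phi^0,b(\widetilde K(z,y)b)^{n-1}\Phi^0\bigr)\,dx\Bigr).
\]
The exponent is bilinear in $(\bar\varphi,\varphi)$. Thus this polynomial and its logarithm have the same bilinear part.

Finally, modulo $z^{B+1}$ the kernel has range at most $(B+1)2^B$. A walk with fewer than $k$ steps then has diameter at most $2^N$, so its contribution is the same on the torus and on $\X$.
\end{proof}

Every monomial $y^Y$ of $\Gamma$ has $\min_cY_c\le4k/m$. It therefore suffices to compute $\Gamma$, for each colour $c$, over the quotient
\[
 \mathcal R_c=\mathcal R\big/\bigl(y_c^{\lfloor4k/m\rfloor+1},\ y_0^{4k+1},\dots,y_{m-1}^{4k+1}\bigr),
\]
and to retain the monomials for which $c$ is the first index minimizing $Y_c$. Each monomial is then counted exactly once. We fix $c$ and work over $\mathcal R_c$ from now on.

\subsection{The local recursion}
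A polynomial is called \emph{admissible} if each of its terms $s^nz^jy^Y\cdot(\text{product of indeterminates})$ has the following properties:
\begin{enumerate}
\item[(A1)] the product has at most $3n$ factors;
\item[(A2)] the degrees of these factors sum to at most $j$;
\item[(A3)] at most $Y_c$ of them belong to variables $\xi$ of colour $c$.
\end{enumerate}
The polynomial \eqref{eq:init} is admissible. Admissibility is preserved by sums, products, contractions and the substitution \eqref{eq:subst}. Over $\mathcal R_c$, a term thus has at most $6k$ factors, of total degree at most $B$, and at most $4k/m$ of them belong to variables $\xi$ of colour $c$.

Let $L_0=\ell_0$, and let $L_1<L_2<\cdots$ be the levels that immediately follow a group of colour $c$. Then $g\le L_{w+1}-L_w\le mg$. We choose $N$ as the first $L_w$ exceeding $B+g$ and define
\[
 U_w=\log\W_{<L_w-g}Z^{[L_w]}.
\]
The polynomial $U_w$ depends on the $\zeta$ of level $L_w$ and, for $w\ge1$, on the $\xi$ of the $g$ preceding levels, which have colour $c$.

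We call $U_w$ \emph{local} if $U_w=\sum_Qu_Q$, summed over the cubes of level $L_w$, with the following properties. The $u_Q$ are translates of one even admissible polynomial that is divisible by $s$, and $u_Q$ involves only variables of cubes contained in $Q^*$. By \eqref{eq:init}, $U_0$ is local.

\begin{proposition}\label{prop:local}
Let $U_w=\sum_Qu_Q$ be local, and write $L=L_w$, $L'=L_{w+1}$. Apply \eqref{eq:subst} to the $u_Q$ at the levels in $[L,L')$, and let $\W$ contract the $\xi$ of the levels in $[L-g,L'-g)$. Then $U_{w+1}=\sum_Pu'_P$ is local, where for a cube $P$ of level $L'$,
\begin{equation}\label{eq:G}
 s\partial_su'_P=[\eta]\log G,\qquad G=\W\prod_{Q\subset P^*}f_Q,\qquad f_Q=\exp\bigl(u_Q+\eta\,\mathbf 1_{Q\subset P}\,s\partial_su_Q\bigr),
\end{equation}
and $\eta$ is a scalar indeterminate with $\eta^2=0$.
\end{proposition}

\begin{proof}
We have $U_{w+1}=\log\W e^{U_w}$. Since $\W$ does not depend on $s$,
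\[
 s\partial_sU_{w+1}=\sum_{Q_0}D_{Q_0},\qquad D_{Q_0}=\frac{\W\bigl[(s\partial_su_{Q_0})\,e^{U_w}\bigr]}{\W e^{U_w}}.
\]
We introduce scalar indeterminates $\lambda_Q$ and $\lambda_*$, where $\lambda_*$ is attached to $Q_0$, and consider
\[
 H=\log\W\exp\Bigl(\sum_Q\lambda_Qu_Q+\lambda_*\,s\partial_su_{Q_0}\Bigr).
\]
Then $D_{Q_0}$ is the coefficient of $\lambda_*$ at $\lambda_Q=1$. All summands are divisible by $s$, so a monomial of $H$ in the $\lambda$ involves at most $2k$ cubes. Its coefficient depends only on the $u_Q$ of these cubes.

Let $h=2^{L'-g}\ge2^L$. The contracted variables in $u_Q$ belong to cubes within distance $2h$ of $Q$ in the maximum norm. By \eqref{eq:cov}, no covariance joins $u_Q$ and $u_{Q'}$ if $Q$ and $Q'$ have distance greater than $(B+4)h$.

Suppose that the cubes of a monomial split into two nonempty sets at such a distance. Setting all other $\lambda$ to zero and using Lemma~\ref{lem:wick}(ii), we see that $H$ becomes a sum of two terms, each depending on one set only. Hence the monomial has coefficient zero. Consequently, for every cube $Q$ that contributes to $D_{Q_0}$, the set $Q^*$ lies within distance $2k(B+6)h\le2^{L'}$ of $Q_0$.

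For $Q_0\subset P$, it follows that $D_{Q_0}$ involves only variables of cubes in $P^*$, and that it is unchanged if we omit all $u_Q$ with $Q\not\subset P^*$. Thus $\sum_{Q_0\subset P}D_{Q_0}=[\eta]\log G$. This polynomial is even, admissible and divisible by $s$, so $s\partial_s$ can be inverted on it. The construction commutes with translations in $2^{L'}\Z^d$, which completes the proof.
\end{proof}

\subsection{Cost of one step}
The product in \eqref{eq:G} involves too many variables to be expanded at once. We therefore eliminate most of them block by block.

\begin{proposition}\label{prop:cost}
The polynomial $u'_P$ can be computed from $u_Q$ in $\exp(Ck^{1-\delta}\log^2k)$ arithmetic operations.
\end{proposition}

We need a bound on the size of sparse index sets, which is proved in Section~\ref{sec:algproofs}.

\begin{lemma}\label{lem:count}
Consider $\varrho$ families of indeterminates, each indexed by $\alpha\in\N_0^d$. The number of monomials whose factors satisfy $\sum(1+|\alpha|)\le2B$ is at most $\exp(C\varrho^{1/(d+1)}B^{d/(d+1)})$.
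\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:cost}]
All variables in \eqref{eq:G} belong to a box of side $5\cdot2^{L'}$. No covariance leaves this box and re-enters it around the torus, so we regard it as a subset of $\R^d$.

\emph{Step 1: owners.} Let a contracted variable of level $\ell$ occur in $f_Q$. We call the cube $O\supset Q$ of level $\max\{\ell,L\}$ its \emph{owner}, and replace the variable by a copy that is private to $O$. By Lemma~\ref{lem:wick}(i), this does not change $G$.

The cube of the variable lies in $O^*$. Hence two copies have nonzero covariance only if their owners have the same level. If the owners have offset $\nu$, then by \eqref{eq:cov} this covariance is divisible by $z^{\max\{0,|\nu|-3d\}}$. By (A1), the operator $\Delta$ acts at most $3k$ times. In every nonvanishing term, the offsets of the owners of the contracted pairs therefore satisfy
\begin{equation}\label{eq:offsets}
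 \sum|\nu|\le B':=B+9dk.
\end{equation}

\emph{Step 2: shifted blocks.} For $r\in\{0,\dots,q-1\}$ and $L\le\ell\le L'$, the \emph{$r$-blocks of level $\ell$} are the sets
\[
 r2^{L'}(1,\dots,1)+q2^\ell\bigl(v+[0,1)^d\bigr),\qquad v\in\Z^d.
\]
Each of them consists of $q^d$ cubes of level $\ell$, and for fixed $r$ the blocks are nested. Since $q$ is odd, $r\mapsto r2^{L'-\ell}$ permutes the residues modulo $q$. Each hyperplane of the grid of level $\ell$ thus bounds $r$-blocks of that level for exactly one $r$. Two owners with offset $\nu$ are therefore separated by the $r$-blocks of their level for at most $|\nu|$ values of $r$.

We introduce indeterminates $t_0,\dots,t_{q-1}$ and multiply each covariance by the product of those $t_r$ for which its owners are separated. This gives a polynomial $G(t)$ with $G(1,\dots,1)=G$. By \eqref{eq:offsets}, its total degree in $t$ is at most $B'$, so each of its monomials $t^X$ has $\min_rX_r\le B'/q$.

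As with the colours, it now suffices to compute $G(t)$ for each $r$ modulo $t_r^{\lfloor B'/q\rfloor+1}$ and all $t_{r'}^{B'+1}$. We then retain the monomials for which $r$ is the first minimizing index.

\emph{Step 3: elimination.} Fix $r$. We write the covariance as $\sC'+\sC''$, where $\sC'$ joins owners in the same $r$-block of their level and $\sC''$ is divisible by $t_r$. We replace each copy by $\xi'+\xi''$, to be contracted with $\sC'$ and $\sC''$, respectively. Terms with more than $2B'/q$ factors from the $\xi''$ vanish after contraction with $\sC''$, and we discard them whenever they arise.

Since the blocks are nested, we can order the cubes $Q\subset P^*$ so that those in any one block are consecutive. We multiply the factors $f_Q$ in this order. After the last cube of a block of level $\ell$, we contract the $\xi'$ whose owners have level $\ell$ and lie in this block. This is legitimate, because these variables occur in no later factor and $\sC'$ joins them to no other variable. At the end, we contract the $\xi''$. At any time, the $\xi'$ that are present belong to the owners in one block of each level.

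\emph{Step 4: size of the polynomials.} All intermediate polynomials are admissible, where copies inherit degree and colour. Recall that $g=O(\log k)$ and $B'=O(k\log k)$. Each term consists of four parts.
\begin{enumerate}
\item[(a)] A monomial in $s,z,y,t,\eta$. There are at most $\exp(C(m+q)\log k)$ of these.
\item[(b)] At most $2B'/q$ factors from the $\xi''$. They are chosen from $\exp(Cmg)$ indeterminates, which gives $\exp(CB'mg/q)$ possibilities.
\item[(c)] Factors from the $\xi'$ of the levels in $[L-g,L)$ and from the $\xi$ of the levels in $[L'-g,L')$. These have colour $c$, so there are at most $4k/m$ of them. They are chosen from at most $Cq^d2^{gd}B^d=k^{O(1)}$ indeterminates, which gives $\exp(Ckm^{-1}\log k)$ possibilities.
\item[(d)] Factors from the $\xi'$ of the levels in $[L,L'-g)$ and from the $\zeta$ of level $L'$. These form $\varrho\le Cq^dmg$ families indexed by $\alpha$. By (A1) and (A2), they satisfy $\sum(1+|\alpha|)\le6k+B\le2B$, so Lemma~\ref{lem:count} applies.
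\end{enumerate}
By \eqref{eq:param}, the logarithms of the counts in (a), (b) and (c) are $O(k^{1-\delta}\log^2k)$. In (d), we have $\varrho\le Ck^{(2d+1)\delta}\log k$ and
\[
 \frac{(2d+1)\delta+d}{d+1}=1-\delta,
\]
so the same bound holds. Every intermediate polynomial thus has at most $\mathcal M=\exp(Ck^{1-\delta}\log^2k)$ terms.

A product of two such polynomials, or one application of $\Delta$, costs $\mathcal M^{O(1)}$ operations. Exponentials, logarithms and contractions are series with $O(k)$ terms. A substitution is carried out term by term, multiplying by at most $6k$ linear forms in succession, and the partial products obey the same bounds. Finally, there are $q$ shifts and at most $(3\cdot2^{mg})^d\le\mathcal M$ factors $f_Q$. The total cost is $\mathcal M^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:trunc}, we can choose $k=\lceil C\log(1/\eps)\rceil$ such that $|\Ah-\widehat A_k|\le\eps$. We compute the rounded data by Lemma~\ref{lem:data}.

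For each of the $m$ colours, we start from \eqref{eq:init} and perform the $O(B)$ steps of Proposition~\ref{prop:local} up to level $N$. The remaining $\xi$ have levels greater than $B$ and hence zero covariance, so their contraction sets them to zero. Inserting a constant field into the last polynomial $u'_P$ and dividing by $2^{Nd}$ therefore gives $\Gamma$ over $\mathcal R_c$. Combining the colours yields $\widehat A_k$ by Proposition~\ref{prop:rep}. By Proposition~\ref{prop:cost}, this takes $\exp(Ck^{1-\delta}\log^2k)$ arithmetic operations.

To obtain the bit complexity, we note that all constants and divisions in the algorithm involve only the ring $\Z[1/(2B+1)!]$. Each step therefore commutes with reduction modulo a prime $p>2B+1$.

Each term of \eqref{eq:Ak} is a product of $2^{-Bd}$, at most $2k$ multiples of $2^{-k^4}$, and at most $k$ integrals over dyadic cubes of products of at most two basis polynomials. The denominator of such an integral divides $2^{O(B^2)}((2B+1)!)^{d+2}$. Hence $((2B+1)!)^{k^6}\widehat A_k$ is an integer matrix whose entries have $k^{O(1)}$ bits. We run the algorithm modulo $k^{O(1)}$ primes $p>2B+1$ of size $k^{O(1)}$ and recover this matrix by the Chinese remainder theorem. This multiplies the cost by $k^{O(1)}$.
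\end{proof}

\begin{remark}
Theorem~\ref{thm:main} is consistent with the lower bound in \cite{Mou}, since the algorithm uses moments of the law and no samples. The result is asymptotic. The constants are very large, and we do not claim an advantage at practical tolerances. We have not treated degenerate coefficients or dependence between the cubes, and we do not know whether a cost polynomial in $\log(1/\eps)$ is possible.
\end{remark}

\section{Technical results}\label{sec:tech}

\subsection{Estimates for the scale decomposition}\label{sec:kernelproofs}

\begin{proof}[Proof of Lemma~\ref{lem:kernel}]
The symbol of $\nabla^\alpha(\nabla^*)^{\alpha'}K_\ell$ is entire. In the inverse Fourier integral, we shift $p$ to $p+\ii\tau$ with $\tau_a=2^{-\ell}\operatorname{sign}x_a$. This is justified by Gaussian decay on $\R^d$ and by periodicity on $\Z^d$, where $\ell\ge0$ and $p\in[-\pi,\pi)^d$. The shift produces the factor $\exp(-2^{-\ell}|x|_1)$. Moreover,
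\[
 |\sigma_a(\pm(p+\ii\tau))|\le C(|p|+2^{-\ell}),\qquad\operatorname{Re}\omega(p+\ii\tau)\ge|p|^2/C-C4^{-\ell}.
\]
Hence $|e^{-t\omega(p+\ii\tau)}|\le C\exp(-4^\ell|p|^2/C)$ on the range of $t$. For $\ell=0$ on $\Z^d$, this holds because $p$ is bounded. The remaining integral is at most
\[
 C^{n+1}4^\ell\int_{\R^d}(|p|+2^{-\ell})^{n+2}e^{-4^\ell|p|^2/C}\,dp\le C^{n+1}\sqrt{n!}\;2^{-\ell(d+n)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cutoff}]
By Lemma~\ref{lem:kernel}, we have $\|K_\ell\|_{L^1}\le C$, $\|K_\ell\|_{L^\infty}\le C2^{-\ell d}$ and $\int|h||K_\ell(h)|\,dh\le C2^\ell$. Let $f(x)$ be a product of $n'\le k$ entries of $b(x+h_1),\dots,b(x+h_{n'})$, with fixed $h_i\in\X$. Then $|f|\le1$, and we claim that
\begin{equation}\label{eq:claim}
 \|K_\ell*f\|\le Ck\,2^{-|\ell|/2},\qquad\ell\ne0.
\end{equation}

Let $\ell>0$. The values $f(x)$ and $f(x')$ are independent unless some $x+h_i$ and $x'+h_{i'}$ lie in the same unit cube. For fixed $x$, this confines $x'$ to a set of measure at most $k^2$. The variance of $K_\ell*f(x)$ is thus at most $Ck^2\|K_\ell\|_{L^1}\|K_\ell\|_{L^\infty}\le Ck^22^{-\ell d}$.

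The mean $\E f$ is $\Z^d$-periodic, and on $\Z^d$ it is constant. The symbol of $K_\ell$ vanishes at $0$, and on $\R^d$ it is at most $\exp(-4^{\ell-1})$ at the other points of $2\pi\Z^d$. This bounds $\|K_\ell*\E f\|$ and proves \eqref{eq:claim} for $\ell>0$.

Let $\ell<0$ and $\X=\R^d$. We have $f(x-h)=f(x)$ unless one of the points $x+h_i$ changes its unit cube. Hence $\|f(\cdot-h)-f\|^2\le4k|h|_1$. Since $\int K_\ell=0$,
\[
 \|K_\ell*f\|\le\int|K_\ell(h)|\,\|f(\cdot-h)-f\|\,dh\le C(k2^\ell)^{1/2},
\]
which completes the proof of \eqref{eq:claim}.

Now let $n\le k$ and $j\ge1$. We write $\Gamma_n^{(j+1)}-\Gamma_n^{(j)}$ as a telescoping sum of fewer than $k$ terms. In each term, $K_{j+1}+K_{-j-1}$ acts on a field $b(K^{(j)}b)^{n'-1}I$ with $n'<k$, and is followed by operators of norm at most one. The entries of this field are superpositions of products $f$ as above, with total weight at most $(Cj)^k$. By \eqref{eq:claim} and the strong convergence of $K^{(j)}$,
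\[
 \sum_{n\le k}|\Gamma_n-\Gamma_n^{(B)}|\le Ck^3\sum_{j\ge B}(Cj)^k2^{-j/2}.
\]
This is at most $2^{-k}$ if $C_0$ is sufficiently large.
\end{proof}

\subsection{Computation of the data}\label{sec:dataproof}

\begin{proof}[Proof of Lemma~\ref{lem:data}]
There are $k^{O(1)}$ numbers to compute, and the moments are covered by Assumption~\ref{ass}. Let $F=\nabla^\alpha(\nabla^*)^{\alpha'}K_\ell$, with symbol $\widehat F$, and let $\Lambda=k^5$. Poisson summation gives
\[
 \sum_{v\in\Z^d}F(2^\ell(\nu+\Lambda v))=(2^\ell\Lambda)^{-d}\sum_p\widehat F(p)\,e^{\ii2^\ell p\cdot\nu},
\]
where $p$ runs over $2\pi(2^\ell\Lambda)^{-1}\Z^d$, intersected with $[-\pi,\pi)^d$ if $\X=\Z^d$. The term $v=0$ is $\kappa_\ell(\nu,\alpha,\alpha')$.

By Lemma~\ref{lem:kernel}, the terms $v\neq0$ sum to at most $2^{O(B^2)}e^{-\Lambda}$. By the Gaussian decay of the symbol, the terms with $2^\ell|p|>\Lambda$ sum to at most $2^{O(B^2)}e^{-\Lambda^2/C}$. Both errors are much smaller than $2^{-k^4}$.

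There remain $O(\Lambda^{2d})$ terms. The one with $p=0$ vanishes. The others are elementary expressions in exponentials, whose only small denominator is $\omega(p)\ge2^{-O(B)}$. They can be evaluated to the required accuracy in $k^{O(1)}$ bit operations.
\end{proof}

\subsection{Algebraic identities and counting}\label{sec:algproofs}

\begin{proof}[Proof of Lemma~\ref{lem:wick}]
(i) By the chain rule, $\Delta_{\sC}[F(T\xi+\zeta)]=(\Delta_{T\sC T^\top}F)(T\xi+\zeta)$. We iterate this identity and set $\xi=0$.

(ii) The mixed terms in Leibniz's rule vanish, so $\Delta_{\sC}(F_1F_2)=(\Delta_{\sC}F_1)F_2+F_1\Delta_{\sC}F_2$. The hypothesis is inherited by the derivatives of $F_1$ and $F_2$. Summing the exponential series gives the claim.

(iii) For $E=\exp(\xi,S\xi)$, direct differentiation gives
\[
 \partial_{\varphi_u}\partial_{\bar\varphi_v}E=\bigl(S_{vu}+(\bar\varphi S)_u(S\varphi)_v\bigr)E,\qquad
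 \partial_{\psi_u}\partial_{\bar\psi_v}E=\bigl(S_{vu}-(\bar\psi S)_u(S\psi)_v\bigr)E.
\]
The trace terms cancel, and $\Delta_{\sC}E=(\xi,S\sC S\xi)E$. The matrix $S_t=S(I-t\sC S)^{-1}$ satisfies $\partial_tS_t=S_t\sC S_t$. Thus $\exp(\xi,S_t\xi)$ and $e^{t\Delta_{\sC}}E$ are polynomials in $t$ that solve $\partial_tF=\Delta_{\sC}F$ with the same initial value. They coincide, and we set $t=1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Treating all indeterminates as commuting only increases the count. For every $\tau>0$, the count is then at most $e^{2B\tau}\prod_\alpha(1-e^{-\tau(1+|\alpha|)})^{-\varrho}$. Moreover,
\[
 -\sum_\alpha\log\bigl(1-e^{-\tau(1+|\alpha|)}\bigr)=\sum_{j\ge1}\frac{e^{-j\tau}}{j(1-e^{-j\tau})^d}\le C\tau^{-d}.
\]
The choice $\tau=(\varrho/B)^{1/(d+1)}$ gives the assertion.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABSY} C. Alber, M. Bachmayr, R. Scheichl and H. Yang, \emph{Efficient localised model reduction for multiscale PDEs via Grassmannian interpolation}, arXiv preprint, October 2026.
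\bibitem{BC} M. Bachmayr and A. Cohen, \emph{Kolmogorov widths and low-rank approximations of parametric elliptic PDEs}, Math. Comp. 86 (2017), 701--724.
\bibitem{BY} M. Bachmayr and H. Yang, \emph{Sparse and low-rank approximations of parametric elliptic PDEs: the best of both worlds}, arXiv:2506.19584.
\bibitem{Bak} B. S. Baker, \emph{Approximation algorithms for NP-complete problems on planar graphs}, J. ACM 41 (1994), 153--180.
\bibitem{BLL} X. Blanc, C. Le Bris and F. Legoll, \emph{Some variance reduction methods for numerical stochastic homogenization}, Philos. Trans. Roy. Soc. A 374 (2016), 20150168.
\bibitem{BCKN} H. L. Bodlaender, M. Cygan, S. Kratsch and J. Nederlof, \emph{Deterministic single exponential time algorithms for connectivity problems parameterized by treewidth}, Inform. and Comput. 243 (2015), 86--111.
\bibitem{BIS} D. C. Brydges, J. Z. Imbrie and G. Slade, \emph{Functional integral representations for self-avoiding walk}, Probab. Surv. 6 (2009), 34--61.
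\bibitem{Chan} T. M. Chan, \emph{Approximate nearest neighbor queries revisited}, Discrete Comput. Geom. 20 (1998), 359--373.
\bibitem{CD} A. Cohen and R. DeVore, \emph{Approximation of high-dimensional parametric PDEs}, Acta Numer. 24 (2015), 1--159.
\bibitem{Fis} J. Fischer, \emph{The choice of representative volumes in the approximation of effective properties of random materials}, Arch. Ration. Mech. Anal. 234 (2019), 635--726.
\bibitem{GN} G. Gallavotti and F. Nicol\`o, \emph{Renormalization theory in four-dimensional scalar fields (I)}, Comm. Math. Phys. 100 (1985), 545--590.
\bibitem{GNO} A. Gloria, S. Neukamm and F. Otto, \emph{Quantification of ergodicity in stochastic homogenization: optimal bounds via spectral gap on Glauber dynamics}, Invent. Math. 199 (2015), 455--515.
\bibitem{GP} K. Golden and G. Papanicolaou, \emph{Bounds for effective parameters of heterogeneous media by analytic continuation}, Comm. Math. Phys. 90 (1983), 473--491.
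\bibitem{GR} L. Greengard and V. Rokhlin, \emph{A fast algorithm for particle simulations}, J. Comput. Phys. 73 (1987), 325--348.
\bibitem{HMS} A. Hannukainen, J.-C. Mourrat and H. T. Stoppels, \emph{Computing homogenized coefficients via multiscale representation and hierarchical hybrid grids}, ESAIM Math. Model. Numer. Anal. 55 (2021), S149--S185.
\bibitem{JKO} V. V. Jikov, S. M. Kozlov and O. A. Oleinik, \emph{Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.
\bibitem{LLM} C. Le Bris, F. Legoll and W. Minvielle, \emph{Special quasirandom structures: a selection approach for stochastic homogenization}, Monte Carlo Methods Appl. 22 (2016), 25--54.
\bibitem{Luck} J. M. Luck, \emph{Conductivity of random resistor networks: an investigation of the accuracy of the effective-medium approximation}, Phys. Rev. B 43 (1991), 3933--3944.
\bibitem{McK} A. J. McKane, \emph{Reformulation of $n\to0$ models using anticommuting scalar fields}, Phys. Lett. A 76 (1980), 22--24.
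\bibitem{Mou} J.-C. Mourrat, \emph{Efficient methods for the estimation of homogenized coefficients}, Found. Comput. Math. 19 (2019), 435--483.
\bibitem{PV} G. C. Papanicolaou and S. R. S. Varadhan, \emph{Boundary value problems with rapidly oscillating random coefficients}, in: Random Fields (Esztergom, 1979), North-Holland, 1981, 835--873.
\bibitem{PS} G. Parisi and N. Sourlas, \emph{Self avoiding walk and supersymmetry}, J. Physique Lett. 41 (1980), L403--L406.
\bibitem{Zb} S. Zbarsky, \emph{Asymptotically faster algorithm for counting self-avoiding walks and self-avoiding polygons}, J. Phys. A 52 (2019), 505001.
\end{thebibliography}

\end{document}
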